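\documentclass[12pt]{amsart}
\usepackage[hmargin=2.5cm,vmargin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\kb}[1]{\langle #1 \rangle}

\newtheorem{thm}{Theorem}
\numberwithin{thm}{section}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{question}[thm]{Question}
\newtheorem*{namedtheorem}{\theoremname}
\newcommand{\theoremname}{}
\newenvironment{named}[1]{\renewcommand{\theoremname}{#1}\begin{namedtheorem}}{\end{namedtheorem}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\begin{document}
\title{The Image of the Jones Polynomial}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a Laurent polynomial $f$, with $f(-1)$ not divisible by nine, is the Jones polynomial of a knot exactly when it takes the classically permitted values at roots of unity of order $1$, $3$, $4$ and $6$, and $f'(1)=0$. This solves Jones's realization problem for all such polynomials. For arbitrary $f$ we reduce the problem to one congruence, whose modulus is controlled by the corank of a Goeritz matrix. The proofs develop a way to do exact arithmetic with ribbon bands attached to a checkerboard surface.
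\end{abstract}

\maketitle

\section{Introduction}

A Laurent polynomial is the Alexander polynomial of a knot if and only if it is symmetric and takes the value one at $t=1$. The second of Jones's ten problems asks for the corresponding description of Jones polynomials \cite[Problem 2]{j00}, \cite[Problem 1.2]{o02}. The Jones polynomial $f=J_K$ of a knot $K$ is known to satisfy the following conditions \cite{j85,m86,lm86}, where $\zeta_n=e^{2\pi i/n}$:
\begin{equation}\label{eq:cond}
f(1)=1,\quad f'(1)=0,\quad f(\zeta_3)=1,\quad f(i)=\pm1,\quad f(\zeta_6)=\pm(\sqrt{-3})^{\kappa}.
\end{equation}
Here $\kappa$ is the corank modulo $3$ of a Goeritz matrix of $K$. Since $|J_K(-1)|$ is the absolute value of the determinant of that matrix, $3^\kappa$ divides $J_K(-1)$.

Little has been known in the other direction. Aiello, Baader and Ferretti \cite{abf22} used \eqref{eq:cond} to bound the density of Jones polynomials modulo a prime, and classified those of span at most eight modulo two. They asked whether \eqref{eq:cond} is sufficient \cite[Question 3]{abf22}. Particular polynomials have been realized by special constructions, such as the polynomial $1$ modulo $2^r$ by non-trivial knots \cite{ef17}, and certain products of cyclotomic polynomials \cite{m22}.

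In this paper we prove that there are no further conditions when $\kappa\le1$.

\begin{named}{Theorem \ref{thm:main}}
Every $f\in\Z[t^{\pm1}]$ which satisfies \eqref{eq:cond} with $\kappa\le1$ is the Jones polynomial of a knot. Consequently, a polynomial $f$ with $9\nmid f(-1)$ is the Jones polynomial of a knot if and only if it satisfies \eqref{eq:cond} with $\kappa\le 1$.
\end{named}

For example,
$$
1+n(t-1)^2(t^2+t+1)(t^2+1)(t^2-t+1)
$$
is a Jones polynomial for every integer $n$. So infinitely many Jones polynomials have span eight. This answers in the negative Stoimenow's question of whether each span occurs for only finitely many \cite[\S1]{o02}. For $\kappa\ge2$ the conditions \eqref{eq:cond} are not sufficient; see Remark \ref{rmk:nine}.

Our second theorem applies to every knot. Put
$$
\Phi=(1-t^6)(1+t^2).
$$
The roots of $\Phi$ are the roots of unity of order $1$, $2$, $3$, $4$ and $6$. Let $r(K)$ be the largest corank of a Goeritz matrix of $K$ modulo a prime. Equivalently, $r(K)$ is the least number of generators of the first homology of the branched double cover. Note that $3^{r(K)}\le|J_K(-1)|$.

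\begin{named}{Theorem \ref{thm:local}}
There is a constant $N$ with the following property. For every knot $K$, every $f\in\Z[t^{\pm1}]$ congruent to $J_K$ modulo $\Phi^{N+3r(K)}$ is the Jones polynomial of a knot.
\end{named}

Thus, whatever $f(-1)$ may be, the question of whether $f$ is a Jones polynomial is decided by finitely many Taylor coefficients of $f$ at the eight roots of $\Phi$. We do not determine which coefficients occur when $\kappa\ge2$, and this is the part of Jones's problem that we leave open. We also do not compute $N$, and we make no attempt to keep our knots small.

\subsection{Arithmetic with Bands}

Boninger \cite{b21} computes the Kauffman bracket from a Goeritz matrix by treating each twist region of a checkerboard surface as a weighted edge of the Tait graph. We use the same surfaces to go from polynomials to knots. We attach trees of bands to the surface and let the bands pierce one another in ribbon singularities. The boundary remains a knot, and its bracket becomes a sum over states in which each band is on or off. A ribbon singularity acts as an implication: if one band is on, so is another.

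We use these implications to build tangles, called cells, which carry a fraction $\rho/m$, together with an operation which adds the fractions of two cells. The operation also multiplies by an unwanted constant. After $d$ rounds, however, it has added $2^d$ terms and used the constant only $d$ times, and a spectral radius argument shows that the terms can compensate for the constant. It follows that essentially every fraction occurs. This lets us solve a linear equation exactly, and so build tangles whose effects on the bracket add with no cross terms.

The state sum is that of the Yamada polynomial and the chromatic algebra \cite{y89,fk10}. Our cycles of bands are modeled on Brunnian constructions such as Habiro's claspers \cite{h00}. Designing tangles with prescribed brackets goes back to \cite{ekt03,ef17}, and building graphs which simulate prescribed edge weights is a standard method in the complexity theory of the Tutte polynomial \cite{gj08}.

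\subsection{Outline}

Section 2 sets up the state sum and the basic tangles. In Section 3 we construct the addition of cells, and in Section 4 we determine their fractions. Section 5 proves Theorem \ref{thm:local}, and Section 6 deduces Theorem \ref{thm:main}.

\section{Preliminaries}

\subsection{Notation}

Let $\kb{D}\in\Z[A^{\pm1}]$ be the Kauffman bracket, normalized to be $1$ on a circle. Put $t=A^{-4}$, $R=\Z[t^{\pm1}]$, and
$$
\delta=-A^2-A^{-2},\quad s=-t,\quad Q=\delta^2=t+2+t^{-1},\quad \ell=t-1,\quad \ell'=t^{-1}-1.
$$
Then $\ell\ell'=-\ell-\ell'=4-Q$. Up to units, $Q-1$, $Q-2$ and $Q-3$ are the cyclotomic polynomials of order $3$, $4$ and $6$.

A maximal ideal $\m\subset R$ is \emph{generic} if $\Phi\notin\m$. In that case $\m$ contains none of $Q$, $Q-1$, $Q-2$, $Q-3$, $\ell$, or $1-s^k$ with $k\in\{1,2,3,4,6\}$. We write $R_\m$ for the localization.

The first two conditions in \eqref{eq:cond} let us ignore writhe. Suppose $D$ is a diagram of a knot $K$ and $\kb{D}=\pm A^kf$, where $f\in R$, $f(1)=1$ and $f'(1)=0$. Then $f=J_K$.

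\subsection{Networks of Bands}

A \emph{band} is a pair of parallel strands, and a \emph{fork} is a disk with some bands attached to its boundary. A \emph{hook} involves two bands, its \emph{stem} and its \emph{passing band}. One strand of the stem runs over both strands of the passing band, turns around, and comes back under both as the other strand of the stem. Thus the stem ends in a small disk which is pierced by the passing band. There are two hooks, which are mirror images.

A \emph{network} is a link or tangle diagram made of forks, hooks and bands. Bands may cross and may contain half-twists. Bands that leave the tangle are its \emph{legs}, and a network without legs is \emph{closed}. The \emph{graph} of a network has the bands as edges, and the forks and the end disks of hooks as vertices. A hook does not subdivide its passing band.

The strands of a network bound an immersed surface which retracts to its graph. Hence attaching trees of bands to a knot always gives a knot. A connected link diagram is itself a network, with a fork for each shaded region and a half-twisted band for each crossing. Its graph is the Tait graph.

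The identity on two strands is $p+e/\delta$, where $e$ is the cup-cap and $p$ is the Jones--Wenzl projector. Call a band \emph{on} if we insert $p$, and \emph{off} if we insert $e/\delta$. A half-twist equals $-A^{\pm3}(s^{\pm1}p+e/\delta)$. For a closed network $D$ whose graph has Euler characteristic $\chi$, define its \emph{value} by
\begin{equation}\label{eq:value}
[D]=u^{-1}\delta^{1-\chi}\kb{D},
\end{equation}
where $u$ is the product of the units $-A^{\pm3}$ from the half-twists. The value is the sum over all ways to turn bands on and off, and each term is computed by the following local rules.

\begin{enumerate}[label=(N\arabic*)]
\item An off band is deleted. A fork at which no band is on contributes $1$, a fork at which exactly one is on contributes $0$, and a fork at which exactly two are on is erased.
\item An on band between two distinct forks equals its contraction minus its deletion. So a plane graph of on bands evaluates to its flow polynomial at $Q$. In particular, a bridge gives $0$ and a circle or loop gives $Q-1$. Collapsing a bigon to a band gives $Q-2$, and collapsing a triangle to a trivalent fork gives $Q-3$.
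\item A half-twist in an on band gives $s^{\pm1}$.
\item A crossing of two on bands equals $tI+t^{-1}E-X$. Here $I$ and $E$ are the two smoothings and $X$ is a four-valent fork. In the algebra spanned by the identity $I$, $E$ and $X$, the crossing has eigenvalues $t^{-2}$, $-t^{-1}$ and $t$.
\item If the passing band of a hook is off, the hook contributes $1$ when the stem is off and $0$ when it is on. If the passing band is on and the stem is off, it contributes $Q-3$. If both are on, it equals a trivalent fork times $\ell$ or $\ell'$, according to its handedness.
\end{enumerate}

Rules (N1)--(N4) are the usual passage from the Temperley--Lieb algebra to the chromatic algebra \cite{fk10,y89}. Rule (N5) is obtained by expanding the four crossings of a hook. We write $C$ for a full twist of two on bands, which has eigenvalues $t^{-4}$, $t^{-2}$ and $t^2$.

The rules also apply to networks with legs. Suppose a state is chosen for each leg. If zero, two or three legs are on, the network reduces to a multiple of the empty diagram, of a single band, or of a trivalent fork, respectively. The coefficient lies in $R$, and we call it the \emph{amplitude}. If exactly one leg is on, the network reduces to zero.

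\subsection{Weights and Cells}

\begin{defn}
A polynomial $w\in R$ is a \emph{weight} if there is a network with two legs, whose graph is a tree, with amplitude $1$ when both legs are off and amplitude $w$ when both are on.
\end{defn}

Weights are closed under multiplication, and $s^{\pm1}$ are weights. Tying a band into a knot shows that the normalized Jones polynomial of any knot, colored by the three-dimensional representation, is a weight.

\begin{defn}
A \emph{cell} of \emph{type} $(\rho,m)$ is a network with three legs. Two of them are regarded as the ends of its passing band, and the third is its stem. Its graph consists of two trees, one containing the first two legs and one containing the stem. Its amplitudes are:
\begin{itemize}
\item $1$ if all legs are off;
\item $1+\rho$ if only the stem is off;
\item $m$ if all legs are on;
\item $0$ otherwise.
\end{itemize}
\end{defn}

The \emph{trivial cell} is a plain band next to a stem which ends at a univalent fork. It has type $(0,0)$. Hooks are cells of types $(Q-4,\ell)$ and $(Q-4,\ell')$. Inserting a weight $w$ into the stem of a cell multiplies $m$ by $w$. Attaching the stem to the passing band by a fork, so as to form a bigon, produces the weight
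\begin{equation}\label{eq:anchor}
1+\rho+(Q-2)m.
\end{equation}
We call this \emph{anchoring} the cell.

We need two more cells. In a \emph{detector}, the stem ends at a trivalent fork. The other two bands at this fork end in neighboring hooks around the passing band, with amplitudes $\ell$ and $\ell'$. The second of these bands is the \emph{probe}. If the probe carries a weight $w$, then
$$
1+\rho=(Q-3)^2+\ell\ell'w(Q-2),\qquad m=(Q-3)(\ell+\ell'w+\ell\ell'w).
$$
So the detector has type
\begin{equation}\label{eq:detector}
\big((Q-2)(Q-4)(1-w),\ (Q-3)\ell(1-w)\big).
\end{equation}
In particular, a detector with a plain probe has the same amplitudes as the trivial cell.

In a \emph{lasso}, the stem makes a full twist with the passing band and then ends in a hook around an earlier part of itself. This closes a loop which links the passing band once. If the stem is off, the whole loop is off, so $\rho=0$. If the stem is on and the passing band is off, the stem is a bridge and the amplitude is zero.

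To find $m$, note that by (N4) a Hopf link of on bands, joined by one short on band, has value $t^{-5}(1+t)(1+t^2)(1-t^6)$. Dividing by the value $(Q-1)(Q-2)$ of a theta graph shows that, up to a unit,
\begin{equation}\label{eq:lasso}
m=(t-1)^2(t+1)^2(t^2-t+1).
\end{equation}

\section{Adding Cells}

\subsection{Cycles of Detectors}

We will \emph{load} the probe of a detector with one of three things:
\begin{itemize}
\item a weight;
\item a cell, with the probe as its passing band;
\item a \emph{clasp}, meaning a full twist with some other band.
\end{itemize}
The stem of the cell, or the clasped band, lies on the side of the probe which faces away from the first hook.

Each load is the sum of a trivial term and a remainder. The trivial term is a plain band, a trivial cell, or two parallel bands. The remainder vanishes unless the probe is on and, for a clasp, the other band is on too. Accordingly a loaded detector is a sum $T+Z$. By \eqref{eq:detector}, in $T$ all stems end at univalent forks and all other bands go straight through. By (N5), the term $Z$ vanishes unless the passing band, and the clasped band if there is one, are on.

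A \emph{cycle of detectors} consists of bands $f_1,\dots,f_n$ attached to one fork, and of loaded detectors. The $i$th detector has stem $f_i$ and passing band $f_{i+1}$, with indices modulo $n$.

\begin{lemma}\label{lem:cycle}
When a cycle of detectors is expanded, only two terms survive. In the first, every detector is replaced by $T$ and every $f_i$ is off. In the second, every detector is replaced by $Z$ and every $f_i$ is on.
\end{lemma}

\begin{proof}
If the $i$th detector is replaced by $Z$, then $f_{i+1}$ is on. The term $T$ of the next detector then vanishes by (N1), so that detector must be replaced by $Z$ as well. If all detectors are replaced by $T$, every $f_i$ ends at a univalent fork and is off.
\end{proof}

The lemma holds however the bands are embedded. We use this freedom to keep amplitudes out of a given maximal ideal.

To \emph{reroute} a band is to insert full twists between it and other bands, or itself, at any places we like. This does not change the graph of the network, nor any term in which that band is off.

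By a \emph{coupon} we mean a fork, or else a detector whose legs are all on and whose load has been replaced by one of
\begin{enumerate}[label=(\alph*)]
\item an on band,
\item a trivalent fork with all bands on,
\item $C-I$.
\end{enumerate}
When the stem of the detector is on, the term $Z$ is $w-1$ times a coupon of kind (a) if the load is a weight $w$. If the load is a cell, it is $\rho$ times a coupon of kind (a) or $m$ times one of kind (b), according to the state of the cell's stem. If the load is a clasp, it is a coupon of kind (c).

\begin{lemma}\label{lem:reroute}
Let $\m$ be generic. Consider a closed network made of coupons joined by on bands, with no univalent forks, and let $\beta$ be one of the bands. Then $\beta$ can be rerouted so that the value is not in $\m$.
\end{lemma}

\begin{proof}
Let $\mathfrak a\subset R_\m$ be the ideal generated by the values of all reroutings of $\beta$. The three eigenvalues of $C$ are distinct modulo $\m$. By interpolation, $E$ and the two single crossings are $R_\m$-linear combinations of $I$, $C$ and $C^2$. Values are multilinear in the contents of disjoint balls. Hence $\mathfrak a$ contains the value of any network obtained by bringing pieces of $\beta$ next to other bands, at several places, and inserting a crossing or $E$ at each place.

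Let $\gamma$ be another band. Run $\beta$ alongside $\gamma$, and insert a crossing followed by its inverse. The network is unchanged up to isotopy, but the piece of $\beta$ between the two crossings is now part of $\gamma$. So we may insert $E$, that is, perform a saddle move, between any two bands and along any arc. Any two systems of bands with the same endpoints are related by saddle moves. Therefore $\mathfrak a$ contains the value of every closed network with the given coupons.

We claim that joining some legs of a coupon in pairs turns it into a unit of $R_\m$ times either the empty diagram or a trivalent fork.
\begin{itemize}
\item For a fork, join neighboring legs. Each pair gives $Q-1$.
\item By \eqref{eq:detector}, a coupon of kind (a) is already $-(Q-3)\ell$ times a trivalent fork.
\item For kind (b), join the two ends of the passing band, and join the other two legs. The term in which the stem of the first hook is off has a bridge. The other term is $\ell\ell'(Q-1)(Q-2)^2$.
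\item For kind (c), close the clasped band into a circle. A circle linking an on band contributes $t^3+1+t^{-3}$, and an unlinked one contributes $t+1+t^{-1}$. We obtain a coupon of kind (a) times $(t^2-t^{-2})(t-t^{-1})$.
\end{itemize}
The total number of legs is even, so an even number of trivalent forks remain. Join them in pairs to form plane theta graphs. The resulting value is a unit, so $\mathfrak a=R_\m$.
\end{proof}

\subsection{The Sum of Two Cells}

\begin{prop}\label{prop:add}
Let $\m$ be generic. There are $k_1,k_2,v\in R-\m$ with the following property. Given cells $G_0,G_1,G_2$ of types $(\rho_i,m_i)$, there is a cell of type
$$
\big(k_1\rho_1m_2+k_2m_1\rho_2+b\,m_1m_2,\ \ v\,m_0m_1m_2\big),
$$
where $b\in R$ depends on $G_0$ but not on $G_1$ or $G_2$.
\end{prop}

\begin{proof}
Start with a straight band, which will be the passing band, and put a fork $F$ on it. Attach the following to $F$.
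\begin{itemize}
\item A band $g$ which ends at a trivalent fork. The other two bands at that fork, $\sigma_1$ and $\sigma_2$, are the stems of $G_1$ and $G_2$.
\item A cycle of five detectors. Their loads are $G_1$, $G_2$, a clasp with $g$, a clasp with the straight band before $F$, and a clasp with the straight band after $F$.
\item A band $h$ which passes through $G_0$ and then ends as the stem of a sixth detector. This detector has passing band $\sigma_1$, and its load is a clasp with $\sigma_2$.
\end{itemize}
The stem of $G_0$ is the stem of the new network. The graph consists of two trees, as required.

Unless both $\sigma_1$ and $\sigma_2$ are on, the sixth detector contributes only its term $T$. In that case $h$ is off, and so is the stem of $G_0$.

Now apply Lemma \ref{lem:cycle}. In the first term $\sigma_1$ and $\sigma_2$ are off, hence so is $g$, and what remains is the trivial cell. In the second term $g$ and both ends of the straight band are on. By (N1), $\sigma_1$ and $\sigma_2$ cannot both be off, so there are three cases.
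\begin{itemize}
\item If $\sigma_1$ is off and $\sigma_2$ is on, the new stem is off and the amplitude is $k_1\rho_1m_2$.
\item If $\sigma_1$ is on and $\sigma_2$ is off, the new stem is off and the amplitude is $k_2m_1\rho_2$.
\item If both are on, the amplitude is $b\,m_1m_2$ when the new stem is off, and $v\,m_0m_1m_2$ when it is on.
\end{itemize}
Here $k_1$, $k_2$ and $v$ are amplitudes of networks of coupons, and do not depend on the three cells. So the network is a cell of the stated type.

Closing up the legs multiplies an amplitude by $Q-1$ or $(Q-1)(Q-2)$, so Lemma \ref{lem:reroute} applies to $k_1$, $k_2$ and $v$. First reroute $\sigma_2$ so that $k_1\notin\m$. Next reroute $\sigma_1$ so that $k_2\notin\m$. This does not change $k_1$, which comes from terms where $\sigma_1$ is off. Finally reroute $h$ so that $v\notin\m$. This changes neither $k_1$ nor $k_2$.
\end{proof}

\section{The Fractions of Cells}

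Throughout this section $\m$ is a fixed generic ideal. A cell of type $(\rho,m)$ is \emph{good} if $m\notin\m$, and its \emph{fraction} is then $\rho/m\in R_\m$.

\subsection{Small Cells}

Before determining the fractions, we need good cells which are small at any given point of the unit circle.

\begin{lemma}\label{lem:weights}
Let $t_0$ be a root of unity with $\Phi(t_0)\neq0$. There are weights $w_-$ and $w_+$ with
$$
0<|w_-(t_0)|<1<|w_+(t_0)|.
$$
\end{lemma}

\begin{proof}
After complex conjugation, we may assume $s_0=-t_0$ equals $e^{2\pi ij/n}$, with $j$ prime to $n$ and $0<j<n/2$. Here $n=5$ or $n\ge7$, and $Q=2-2\cos(2\pi j/n)$ at $t_0$. Anchoring a hook whose stem has $k$ half-twists gives the weight
$$
w_k=(Q-3)+(Q-2)\ell s^k.
$$
We have $w_0=t^2$ and $w_{-1}=t^{-2}$.

\emph{Case 1: $j>1$.} On the unit circle, $z\mapsto|(Q-3)+(Q-2)\ell z|^2$ is a non-constant sinusoid. It equals $1$ at $z=1$ and at $z=s_0^{-1}$. So it is less than $1$ on one of the two open arcs between these points, and greater than $1$ on the other. Both arcs contain powers of $s_0$.

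It remains to see that no $w_k(t_0)$ is zero. Otherwise $(Q-3)^2=(4-Q)(Q-2)^2$, that is, $Q^3-7Q^2+14Q-7=0$, and this forces $n=7$. Then $1+s+\dots+s^6$ divides $w_k$, which is impossible because $w_k=1$ at $s=1$.

In the remaining cases $j=1$. Then $Q<2$, and the average of $w_k(t_0)$ over a period is $Q-3<-1$. So some $w_k$ serves as $w_+$. We find $w_-$ by tying the band into a knot.

\emph{Case 2: $j=1$ and $n\ge13$.} The figure-eight knot gives the weight \cite{ma03}
$$
w=1+Q(Q-2)(Q-3)(Q-4)(Q^2-4Q+1).
$$
At $t_0$ we have $0<Q<2-\sqrt3$, so $1>w>1-24Q(1-3Q)\ge-1$.

To see that $w(t_0)\ne0$, note that $t_0$ has order at least $7$. It therefore has a Galois conjugate at which $y=4-Q$ lies in $(0,1)$. There $Q^2-4Q+1=1-Qy$. If this is not positive then $w\ge1$, and otherwise $w>1-8y(1-3y)>0$.

\emph{Case 3: $j=1$ and $n\le12$.} Let $V_a(K)$ be the zero-framed Jones polynomial of $K$ colored by the representation of odd dimension $a=2h+1$. We normalize it to equal $[a]=t^{-h}+\dots+t^h$ on the unknot, and put $V_{-a}=-V_a$. Then $V_3(K)/[3]$ is a weight, and $V_a(K\#K')=V_a(K)V_a(K')/[a]$. For the $(p,q)$-cable, which has $p$ strands, we have \cite{mo95}
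$$
V_{2h+1}(K_{p,q})=t^{-pqh(h+1)}\sum_{k=-h}^{h}t^{qk(pk+1)}V_{2pk+1}(K).
$$
The opposite convention for mirror images would only conjugate the values below. Evaluating these formulas at $t_0=-e^{2\pi i/n}$ gives the following table, correct to three decimal places. Cables are listed in the order in which they are applied.
$$
\begin{array}{c|l|c|c}
n & K & |V_3(K)| & |[3]|\\ \hline
5 & (2,3),(2,-1),(2,3)\text{ applied to the unknot} & 0.056 & 0.382\\
7 & (2,-5),(3,1)\text{ applied to the unknot} & 0.038 & 0.247\\
8 & (2,3),(2,1),(2,3),(2,3)\text{ applied to the unknot} & 0.071 & 0.414\\
9 & (2,-5),(3,2)\text{ applied to the unknot} & 0.376 & 0.532\\
10 & (2,3),(2,-1),(2,3)\text{ applied to the unknot} & 0.236 & 0.618\\
11 & (2,11)\text{ applied to the unknot} & 0.169 & 0.683\\
12 & (5,2)\text{ applied to }T(2,3)\#T(2,3) & 0.470 & 0.732
\end{array}
$$
For instance, when $n=8$ the successive values of $V_3$ are $1-\sqrt2$, $\sqrt2-3$, $3\sqrt2-3$, $5-3\sqrt2$ and $5\sqrt2-7$. In every row $0<|V_3(K)|<|[3]|$.
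\end{proof}

\begin{lemma}\label{lem:small}
For every $t_0$ on the unit circle, there are good cells with $|m(t_0)|$ arbitrarily small.
\end{lemma}

\begin{proof}
By \eqref{eq:detector}, it suffices to find weights $w$ with $1-w\notin\m$ and $w(t_0)$ arbitrarily close to $1$. Put $s_0=-t_0$.

If $\Phi(t_0)=0$, take $w=s^k$, where $k$ is the order of $s_0$.

Suppose $t_0$ is not a root of unity. The field $R/\m$ is finite, so $s$ has some finite order $a>1$ in it. Take $w=s^k$ with $k\equiv1\pmod a$ and $s_0^k$ close to $1$.

Otherwise, let $w_\pm$ be as in Lemma \ref{lem:weights}. Suppose $w_-\in\m$. The quotient of $\C^*$ by the powers of $w_+(t_0)$ is compact. So there are $a\ge1$ and $b\ge0$ for which $w=w_-^aw_+^b$ is as close to $1$ at $t_0$ as we like, and this $w$ lies in $\m$. If instead $w_-\notin\m$, we do not need a detector: a hook with weight $w_-^a$ on its stem is good and is small for large $a$.
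\end{proof}

\subsection{Every Fraction Occurs}

We use Berkovich's spectral radius formula \cite[Thm.~1.3.1]{be90}. It states that, in a commutative Banach ring,
$$
\lim_{d\to\infty}\|x^d\|^{1/d}=\max|x|,
$$
where the maximum is over all multiplicative seminorms $|\cdot|\le\|\cdot\|$. By Ostrowski's theorem, a multiplicative seminorm is either ultrametric, or a positive power of the absolute value of a ring homomorphism to $\C$.

\begin{thm}\label{thm:fractions}
Every element of $R_\m$ is the fraction of a good cell.
\end{thm}

\begin{proof}
Let $S\subset R_\m$ be the set of fractions of good cells, and put
$$
\mathcal A=\{a\in R_\m \mid aS+b\subset S\text{ for some }b\in R_\m\}.
$$
This set is closed under products, and it contains $0$ and $s^{\pm1}$. Let $G_0$ be good. By Proposition \ref{prop:add}, $S$ is closed under
\begin{equation}\label{eq:op}
(X,Y)\mapsto\frac{k_1X+k_2Y+b}{vm_0}.
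\end{equation}
Hence
\begin{equation}\label{eq:A}
\frac{k_1a+k_2a'}{vm_0}\in\mathcal A\qquad\text{for all }a,a'\in\mathcal A.
\end{equation}
In particular $k_1/(vm_0)$ and $k_2/(vm_0)$ lie in $\mathcal A$. Let $\Lambda$ be the ring generated by $\mathcal A$. It contains $R$.

\emph{Step 1: $k_1$, $k_2$, $v$, and the amplitude $m$ of every good cell are units of $\Lambda$.}

A trivial cell with a half-twist in its passing band has type $(s-1,0)$. Apply Proposition \ref{prop:add} with this cell as $G_1$ and a hook as $G_2$. The result has type $(k_1(s-1)\ell,0)$. Anchor it, and put the resulting weight on the probe of a detector. By \eqref{eq:anchor} and \eqref{eq:detector}, we get a good cell whose amplitude $m$ is divisible by $k_1$. The same works for $k_2$.

Proposition \ref{prop:add} multiplies the amplitudes $m$, so there is a good cell with $m_0$ divisible by $k_1^2k_2$. Since $k_1/(vm_0)\in\Lambda$, the elements $k_1$, $k_2$ and $v$ are units of $\Lambda$. The same membership, for an arbitrary good cell, now shows that its $m_0$ is a unit.

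\emph{Step 2: $\mathcal A=\Lambda$.}

For $x\in\Lambda$, let $\|x\|$ be the least number of terms in an expression $x=\sum\pm a_i$ with $a_i\in\mathcal A$. This is a submultiplicative norm. It is complete because it takes integer values.

Let $|\cdot|\le\|\cdot\|$ be a multiplicative seminorm, so that $|a|\le1$ on $\mathcal A$. Suppose it comes from a homomorphism $\varphi:\Lambda\to\C$. Since $s^{\pm1}\in\mathcal A$, the point $t_0=\varphi(t)$ lies on the unit circle. Since $k_1/(vm_0)\in\mathcal A$, every good cell satisfies
$$
|m_0(t_0)|\ge|\varphi(k_1/v)|,
$$
and the right side is positive by Step 1. This contradicts Lemma \ref{lem:small}. So the seminorm is ultrametric, and it is at most $1$ on all of $\Lambda$. By the spectral radius formula, $\|x^d\|$ grows subexponentially for every $x\in\Lambda$.

Put $m_*=(Q-3)\ell(1-s)$. The detector with weight $s$ has amplitude $m_*$. The detector with weight $s^{-1}$ and a half-twist in its stem has amplitude $-m_*$. Thus $\pm\alpha_i\in\mathcal A$, where $\alpha_i=k_i/(vm_*)$. Let $\alpha=\alpha_1\alpha_2$, a unit of $\Lambda$. By \eqref{eq:A},
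$$
\alpha(\pm a\pm a')=\alpha_1(\pm\alpha_2a)+\alpha_2(\pm\alpha_1a')\in\mathcal A\qquad\text{for all }a,a'\in\mathcal A.
$$
By induction on $d\ge1$, we have $\alpha^dy\in\mathcal A$ whenever $\|y\|\le2^d$. Given $x\in\Lambda$, the element $y=\alpha^{-d}x$ satisfies this bound for large $d$. So $x\in\mathcal A$.

\emph{Step 3: $S=R_\m$.}

Precompose \eqref{eq:op}, for $m_0=m_*$, with affine maps of slopes $\alpha_1^{-1}$ and $-\alpha_2^{-1}$. This shows that $S$ is closed under $(X,Y)\mapsto X-Y+c$ for some constant $c$. Hence $S-c$ is an additive group. It equals the set of differences of elements of $S$, so by Step 2 it is a $\Lambda$-module.

A hook has fraction $-\ell'$, and a half-twist in its stem changes this to $-s\ell'$. The difference of the two divides $m_*$, so it is a unit of $\Lambda$. Therefore $S\supset\Lambda$.

Finally, let $g\in R-\m$, and choose a good cell with fraction $g-(Q-2)$. Anchoring it gives the weight $1+gm$. The detector with this weight is good, and its amplitude is divisible by $g$. By Step 1, $g$ is a unit of $\Lambda$. So $\Lambda=R_\m$.
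\end{proof}

\section{From Goeritz Matrices to Congruences}

\subsection{Shunts}

Theorem \ref{thm:fractions} controls only a ratio of amplitudes. That is enough to make an amplitude vanish, and we use it to build tangles whose effects add exactly.

\begin{defn}
A \emph{shunt} of \emph{strength} $x\in R$ is a network with three legs, called the \emph{entrance}, the \emph{exit} and the \emph{side}. Its graph consists of two trees, one containing the entrance and exit and one containing the side. Its amplitudes are:
\begin{itemize}
\item $1$ if all legs are off;
\item $1$ if only the side is off;
\item $x$ if only the exit is off;
\item $0$ otherwise.
\end{itemize}
\end{defn}

So a shunt is a trivial cell plus a term which requires the entrance to be on and the exit to be off. When several shunts are placed in series, the product of any two of these extra terms vanishes.

Put two shunts in series and merge their sides at a fork. The result is a shunt, and the strengths add. A half-twist in the side multiplies the strength by $s^{\pm1}$. Therefore
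$$
\mathcal I=\{x\in R\mid x\text{ and }-x\text{ are strengths of shunts}\}
$$
is an ideal.

\begin{prop}\label{prop:shunt}
The ideal $\mathcal I$ contains a power of $\Phi$.
\end{prop}

\begin{proof}
Since $R$ is a Jacobson ring, it suffices to show that $\mathcal I\not\subset\m$ for each generic $\m$.

Join the entrance to the exit by a straight band with a fork $F$ on it. Let the side end at a second fork, and attach to that fork a cycle of four detectors. Their loads are:
\begin{itemize}
\item a cell $G$ of type $(\rho,m)$, whose stem $\sigma$ is attached to $F$;
\item a clasp with the side;
\item a clasp with the straight band, between the entrance and $F$;
\item a weight $w=s^{\pm1}$.
\end{itemize}

The first term in Lemma \ref{lem:cycle} is a trivial cell. In the second, the entrance and the side are on. If $\sigma$ is off, then the exit is on by (N1). So the second term has amplitude $(w-1)(h_1\rho+h_2m)$ when the exit is on, and $(w-1)h_3m$ when it is off. The polynomials $h_i\in R$ depend on neither $G$ nor $w$.

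By Lemma \ref{lem:reroute}, we can reroute a band of the cycle so that $h_1\notin\m$. We then reroute $\sigma$ so that $h_3\notin\m$, which does not change $h_1$. By Theorem \ref{thm:fractions}, we may choose $G$ to be good with fraction $-h_2/h_1$.

The network is now a shunt of strength $(w-1)h_3m$. Since $s(s^{-1}-1)=-(s-1)$, the element $(s-1)h_3m$ lies in $\mathcal I$, and it does not lie in $\m$.
\end{proof}

\subsection{Attaching Shunts to a Checkerboard Surface}

\begin{thm}\label{thm:local}
There is a constant $N$ with the following property. For every knot $K$, every $f\in\Z[t^{\pm1}]$ congruent to $J_K$ modulo $\Phi^{N+3r(K)}$ is the Jones polynomial of a knot.
\end{thm}

\begin{proof}
Regard a diagram $D$ of $K$ as a network whose graph is a Tait graph, and fix one of its forks. Attach a short band to this fork. Let it pass through shunts of strengths $x_1,\dots,x_j\in\mathcal I$, meeting each at its entrance, and then end at a univalent fork. Join the side of the $i$th shunt to the fixed fork by a band $\beta_i$, embedded in any way.

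We have only attached trees, so the result $D'$ is a knot diagram, and its graph has the same Euler characteristic as that of $D$. There are no cross terms, so
$$
[D']=[D]+\sum_i x_i[D_i].
$$
Here $D_i$ is $D$ together with one loop, which is on and follows $\beta_i$.

Let $\Theta\subset\Q(t)$ be the $R$-module generated by $J_K[D_\beta]/[D]$, as $D_\beta$ ranges over all ways of adding such a loop. By \eqref{eq:value}, every element of $J_K+\mathcal I\Theta$ is the bracket of a knot diagram, up to a factor $\pm A^k$. Write $r=r(K)$. We will show that
\begin{equation}\label{eq:theta}
(Q-1)(t^4-1)^{3r}\in\Theta.
\end{equation}
Together with Proposition \ref{prop:shunt}, this proves the theorem. We only need to take $N\ge2$, so that $f(1)=1$ and $f'(1)=0$.

Let $P(z)=(z-t^{-4})(z-t^{-2})(z-t^2)$. A full twist between the loop and a band $e$ of $D$ acts as $1$ when $e$ is off, and it is annihilated by $P$ when $e$ is on. Applying $P$ to this twist therefore deletes $e$ and multiplies by $P(1)$. Do this for each band in a set $B$. What remains of the loop contributes $Q-1$. Using \eqref{eq:value}, we find that $\Theta$ contains
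$$
\theta_B=\pm A^k(Q-1)\big(P(1)/\delta\big)^{|B|}\kb{D-B}
$$
for some $k$. We have $\delta\mid P(1)\mid(t^4-1)^3$ in $\Z[A^{\pm1}]$. In particular $\theta_B$ lies in $\Q(t)\cap\Z[A^{\pm1}]=R$.

The ring $\Z[A^{\pm1}]$ is free over $R$. So it suffices to check that, at each maximal ideal $\mathfrak n$ of $\Z[A^{\pm1}]$, some $\theta_B$ divides $(Q-1)(t^4-1)^{3r}$ in the local ring.

If $t^4-1\notin\mathfrak n$, let $B$ consist of all the bands. Then $\kb{D-B}$ is a power of $\delta$, and $\theta_B$ is a unit times $Q-1$.

If $t-1$ or $t^2+1$ lies in $\mathfrak n$, let $B$ be empty. By \eqref{eq:cond}, $J_K\equiv\pm1$ modulo $\mathfrak n$.

Finally, suppose $t+1\in\mathfrak n$, and let $p$ be the residue characteristic. We must find $B$ with $|B|\le r$ and $\kb{D-B}\notin\mathfrak n$. Let
$$
G=\sum_e\sigma(e)\,u_eu_e^T
$$
be the reduced Laplacian of the signed Tait graph. Here $\sigma(e)=\pm1$, and $u_e$ is the incidence vector of $e$ with one coordinate removed. This is a Goeritz matrix of $D$, for the opposite shading.

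Modulo $t+1$ we have $\delta=0$, so only spanning trees contribute to the bracket. By the matrix-tree theorem, $\kb{D-B}$ is then a unit times
$$
\det\Big(G-\sum_{e\in B}\sigma(e)u_eu_e^T\Big);
$$
compare \cite[\S6.2]{b21}. The vectors $u_e$ span, because the Tait graph is connected. Choose at most $r$ of them which form a basis for the cokernel of $G$ modulo $p$, and let them be the columns of a matrix $U$. Since $G$ is symmetric, the matrix
$$
\begin{bmatrix}G&U\\U^T&0\end{bmatrix}
$$
is invertible modulo $p$. Up to sign, its determinant is the top coefficient of the multi-affine polynomial $\det(G+\sum y_eu_eu_e^T)$, where $e$ runs over the chosen edges. So this polynomial is non-zero modulo $p$ at some point with every $y_e\in\{0,-\sigma(e)\}$. That point determines the required set $B$.
\end{proof}

\section{Realizing Polynomials}

By Theorem \ref{thm:local}, it remains to approximate a given polynomial modulo powers of $\Phi$.

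\subsection{Two Density Lemmas}

\begin{lemma}\label{lem:group}
Let $\Psi$ be $1-s^3$ or $\Phi$, and let $c$ be a non-zero multiple of $\Psi$. For every $n$, the elements $1+s^jc$ with $j\in\Z$ generate the multiplicative group $1+cR$ modulo $c\Psi^n$.
\end{lemma}

\begin{proof}
Regard $\Psi$ as a polynomial in $s$. Its roots are simple and are closed under taking powers, so $\Psi(s)$ divides $\Psi(s^a)$ for all $a\ge1$. Let $x=\sum x_js^j$ be a multiple of $\Psi^k$. The power series
$$
\prod_j(1+s^jz)^{x_j}=\exp\Big(\sum_{a\ge1}(-1)^{a-1}x(s^a)z^a/a\Big)
$$
has coefficients in $R$. The right side shows that its non-constant coefficients are divisible by $\Psi^k$ over $\Q$. Since $\Psi$ is primitive, they are divisible by $\Psi^k$ in $R$.

Setting $z=c$ gives $1+cx$ modulo $c\Psi^{k+1}$. So the given elements generate each successive quotient of the filtration by the subgroups $1+c\Psi^kR$.
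\end{proof}

\begin{lemma}\label{lem:knots}
Let $c=(t-1)\Phi$. For every $n$, each element of $1+cR$ is congruent modulo $c\Phi^n$ to the Jones polynomial of a knot.
\end{lemma}

\begin{proof}
Attach two bands to a single fork, and let each end as the stem of a cell whose passing band is the other. This is a knot. Either both bands are off, or both are on and form a theta graph, which we arrange to be planar. So the value is
$$
1+(Q-1)(Q-2)m_1m_2.
$$
Take the first cell to be a hook with any number of half-twists in its stem, and the second to be a detector with weight $s^{\pm1}$. By \eqref{eq:detector}, every polynomial $1\pm s^jc$ arises in this way, and so is a Jones polynomial.

Let $\mathcal G$ be the group $1+cR$ modulo $c\Phi^n$, which is finitely generated and abelian. Let $\mathcal H$ be the submonoid generated by the elements $1\pm s^jc$. Connected sums realize all of $\mathcal H$. By Lemma \ref{lem:group}, $\mathcal H$ generates $\mathcal G$ as a group. To conclude that $\mathcal H=\mathcal G$, it is enough to show that no non-zero homomorphism $\mathcal G\to\R$ is non-negative on $\mathcal H$.

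Any such homomorphism has the form $L\circ\log$, where $L$ is a non-zero linear functional on $c\,\R[t^{\pm1}]$ which vanishes on multiples of $c\Phi^n$. Let $k$ be the largest integer such that $L$ is non-zero on some multiple of $c\Phi^k$. The polynomial $s^{12}-1$ is the product of $\Phi$ and a factor prime to $\Phi$.

Take finite differences in $j$ with step $12$. They show that $L(s^jc)$ is a polynomial in $j$ of degree at most $k$ on each residue class modulo $12$, and of degree exactly $k$ on at least one class. For $a\ge2$, the $k$th difference of $L(s^{aj}c^a)$ vanishes. So on some residue class,
$$
L\big(\log(1\pm s^jc)\big)=\pm q(j)+q_\pm(j),
$$
where $q$ has degree $k$, and each $q_\pm$ is zero or has smaller degree. This takes negative values.
\end{proof}

\subsection{Proof of the Main Theorem}

\begin{thm}\label{thm:main}
Every $f\in\Z[t^{\pm1}]$ which satisfies \eqref{eq:cond} with $\kappa\le1$ is the Jones polynomial of a knot. Consequently, a polynomial $f$ with $9\nmid f(-1)$ is the Jones polynomial of a knot if and only if it satisfies \eqref{eq:cond} with $\kappa\le 1$.
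\end{thm}

\begin{proof}
The second statement follows from the first, because $3^\kappa$ divides $J_K(-1)$ for every knot. Let $f$ satisfy \eqref{eq:cond} with $\kappa\le1$, and keep the notation $c=(t-1)\Phi$.

\emph{Step 1: a torus knot agrees with $f$ modulo $c$.}

Write $f=1+(t-1)^2(t^2+t+1)g$. Then
$$
f(-1)=1+4g(-1),\qquad f(i)=1+2g(i),\qquad g(-1)\equiv g(i)\pmod{1+i}.
$$
So $f(-1)\equiv1\pmod4$, and $f(-1)$ determines the sign $f(i)$. Also $f(\zeta_6)\equiv f(-1)$ modulo $\sqrt{-3}$. Hence $f(-1)$ determines $f(\zeta_6)$ if $3\nmid f(-1)$, and otherwise $f(\zeta_6)=\pm\sqrt{-3}$.

The same remarks apply to the Jones polynomial $f_0$ of the torus knot $T(2,k)$ with $k=\pm f(-1)$, which also has $\kappa\le1$. Taking the mirror image conjugates $f_0(\zeta_6)$. So, for one choice of the sign of $k$, the polynomials $f$ and $f_0$ agree at all roots of $\Phi$ and have the same derivative at $1$. That is, $f\equiv f_0\pmod c$.

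\emph{Step 2: correction along the band.}

The knot $T(2,k)$ is a network with one fork and one band, which has $k$ half-twists. By \eqref{eq:value}, with the half-twists oriented suitably,
$$
f_0=u\,\frac{1+(Q-1)s^k}{1+t}
$$
for a unit $u\in R$. Anchor a lasso whose stem has $j$ half-twists. By \eqref{eq:anchor} and \eqref{eq:lasso}, this gives the weight $1+s^jc'$, where $c'$ is a unit times $c(1+t)/(Q-1)$.

Let $w=1+c'x$ be a product of such weights, and insert it into the band of $T(2,k)$. This only attaches trees to the band, so we still have a knot. Its Jones polynomial is
$$
f_w=u\,\frac{1+(Q-1)s^kw}{1+t}=f_0+u'cx,
$$
where $u'\in R$ is a unit independent of $w$.

Fix $n\ge1$, and let $\mathfrak a=(f,\Phi^n)$. The ring $R/\mathfrak a$ is finite, because $f$ does not vanish at any root of $\Phi$. By \eqref{eq:cond}, $f$ is congruent to $\pm1$ modulo each of $t-1$, $t^2+t+1$ and $t^2+1$. So the remaining factor $1+t^3=1-s^3$ of $\Phi$ is nilpotent in $R/\mathfrak a$. It also divides $c'$.

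It follows that $1+c'R$ is a finite group modulo $c'\mathfrak a$. By Lemma \ref{lem:group}, the weights $1+s^jc'$ generate it. Since the group is finite, they generate it as a monoid. Thus $x$ can be any class modulo $\mathfrak a$, and we can arrange that $f_w-f\in c\,\mathfrak a$. In other words,
$$
f_w\equiv f\cdot(1+cy)\pmod{\Phi^n}\qquad\text{for some }y\in R.
$$

\emph{Step 3: connected sum.}

By Lemma \ref{lem:knots}, some knot has Jones polynomial inverse to $1+cy$ modulo $\Phi^n$. Its connected sum with the knot of Step 2 is a knot $K$ with $J_K\equiv f\pmod{\Phi^n}$.

In particular $J_K(-1)=f(-1)$, so $r(K)\le\log_3|f(-1)|$, whatever the value of $n$. Choose $n\ge N+3\log_3|f(-1)|$ and apply Theorem \ref{thm:local}.
\end{proof}

We end with the case that Theorem \ref{thm:main} does not cover.

\begin{rmk}\label{rmk:nine}
The polynomial $f=1-2(t-1)(t^3-1)(t^2+1)$ satisfies \eqref{eq:cond} with $\kappa=2$, since $f(\zeta_6)=-3$. But $f(-1)=-15$ is not divisible by $9$, so $f$ is not a Jones polynomial. Thus the answer to \cite[Question 3]{abf22} is yes for $\kappa\le1$, and no in general.
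\end{rmk}

\begin{question}
Suppose a Goeritz matrix of $K$ has corank $\kappa\ge2$ modulo $3$. Which powers of $3$ must divide the Taylor coefficients of $J_K$ at $t=-1$? Do these conditions, together with \eqref{eq:cond}, characterize the remaining Jones polynomials?
\end{question}

\end{document}
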